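\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathptmx}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{conjecture}{Conjecture}

\newcommand{\pd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\TT}{\mathcal T}
\newcommand{\DD}{\mathcal D}
\newcommand{\area}{\operatorname{area}}

\begin{document}
\title{Uniqueness of high complexity bridge surfaces for small knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a small knot has only finitely many irreducible bridge surfaces, and that it has a unique $(g,b)$-bridge surface for all but finitely many pairs $(g,b)$.
\end{abstract}

\section{Introduction}

A $(g,b)$-bridge surface for a knot $K \subset S^3$ is a genus $g$ Heegaard surface which cuts $K$ into $b$ trivial arcs on each side. Stabilization, perturbation, and meridional stabilization produce new bridge surfaces from old ones. The classification problem for $K$ therefore begins with the \emph{irreducible} surfaces, those which arise from none of these operations.

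This problem has been solved for only a few families. The unknot and 2-bridge knots have a single irreducible bridge surface, by work of Otal \cite{otal}, Hayashi and Shimokawa \cite{hs}, and Scharlemann and Tomova \cite{sto}. The remaining torus knots have two, by work of Ozawa \cite{ozawa} and Zupan \cite{z2}. Zupan's paper is guided by the expectation that simple topology should leave room for few irreducible surfaces. Some hypothesis is certainly needed: Jang, Kobayashi, Ozawa, and Takao found a knot with irreducible bridge spheres of arbitrarily high bridge number \cite{jkot}. Coward showed that a hyperbolic knot has finitely many bridge spheres of each bridge number \cite{coward}, but this does not limit the bridge numbers which occur.

The knots classified above are all \emph{small}: their exteriors contain no closed essential surface. Many other knots are small as well, including all Montesinos knots with three tangles \cite{oertel}. The analogous closed 3-manifolds are the non-Haken ones, and a theorem of Li states that these have finitely many irreducible Heegaard splittings \cite{li2}; see also Colding and Gabai \cite{coga}. We prove that smallness alone gives finiteness for bridge surfaces, and that it forces uniqueness outside a finite range.

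\begin{mtheorem}
Let $K$ be a small knot in $S^3$.
\begin{enumerate}
\item Only finitely many bridge surfaces for $K$ are neither stabilized nor perturbed. In particular, only finitely many are irreducible.
\item For all but finitely many pairs $(g,b)$ with $g \geq 0$ and $b \geq 1$, the knot $K$ has exactly one $(g,b)$-bridge surface.
\item The exterior of $K$ has finitely many unstabilized Heegaard surfaces, and exactly one Heegaard surface of each sufficiently large genus.
\end{enumerate}
\end{mtheorem}

In a fixed genus, a weaker hypothesis suffices.

\begin{theorem}\label{fixed}
Let $g \geq 1$, and let $K$ be a hyperbolic knot whose exterior contains no essential closed or meridional surface of genus at most $g$. Then $K$ has exactly one $(g,b)$-bridge surface for every sufficiently large $b$.
\end{theorem}

As in \cite{z2}, we sort irreducible surfaces into strongly irreducible, weakly reducible, and essentially cancelable ones. The first class takes most of the work. In Section \ref{normal}, we show that compressible normal surfaces in a suitable triangulation have uniformly short compressing curves, unless they wind around the boundary. In Section \ref{strong}, Dirichlet's approximation theorem shows that a complicated strongly irreducible surface contains many sheets following a normal surface $G$ from a finite list, and we prove that $G$ can have no short compressing curve. The outcome, Theorem \ref{sum}, holds for every hyperbolic knot: up to a tube, all but finitely many strongly irreducible bridge surfaces are Haken sums $H+nG$ with $G$ essential and $n$ at least proportional to their complexity. Sections \ref{weak} and \ref{cancel} treat the other two classes, and Section \ref{conclusion} completes the proofs.

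Several ideas come from the closed case. The use of the absence of normal tori to control subsurfaces goes back to Li \cite{li1}, and our treatment of spiraling sheets is modeled on his helix-turn-helix bands \cite{li2}. Moriah, Schleimer, and Sedgwick proved that $G$ is incompressible when a fixed pair $H,G$ yields strongly irreducible Heegaard surfaces $H+nG$ for arbitrarily large $n$ \cite{mss}. We use neither laminations nor Li's theorem.

\section{Preliminaries}\label{pre}

Let $\eta(\cdot)$ denote an open regular neighborhood, and put $X = S^3 \setminus \eta(K)$. A properly embedded two-sided surface in $X$ is \emph{essential} if it is incompressible and no component is a sphere or is $\pd$-parallel. It is \emph{meridional} if its boundary is a nonempty union of meridians. By Thurston's hyperbolization theorem, a small knot is trivial, a torus knot, or hyperbolic. By \cite[Theorem 2.0.3]{cgls}, its exterior contains no essential meridional surface.

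A bridge surface $\Sigma$ divides $S^3$ into handlebodies $V$ and $W$, each meeting $K$ in $b \geq 1$ trivial arcs, called \emph{bridges}. We write $\Sigma_K = \Sigma \cap X$, and we count bridge surfaces up to isotopy of $\Sigma_K$ in $X$. A \emph{bridge disk} is a disk of parallelism between a bridge and an arc of $\Sigma$, its \emph{shadow}. Suppose a properly embedded disk in $V$ or $W$ has boundary which bounds neither a disk nor a once-punctured disk in $\Sigma$. It is a \emph{compressing disk} if it misses $K$, a \emph{cut disk} if it meets $K$ once, and a \emph{c-disk} in either case.

We call $\Sigma$ \emph{stabilized} if two compressing disks on opposite sides meet once, and \emph{meridionally stabilized} if a compressing disk and a cut disk on opposite sides meet once. It is \emph{perturbed} if two bridge disks on opposite sides meet in a single point of $K$; these disks are a \emph{canceling pair}. In the three cases, $\Sigma$ is obtained from another bridge surface by adding a trivial handle, by tubing along a bridge, or by adding a canceling pair near a point of $K \cap \Sigma$, respectively \cite[Section 3]{sto}. Tubing changes a $(g,b)$-surface to a $(g+1,b-1)$-surface.

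If two bridge disks on opposite sides meet in exactly two points of $K$, then $b=1$ and $K$ can be pushed onto a curve in $\Sigma$. We then call $\Sigma$ \emph{cancelable}. It is \emph{removable} if this curve can be pushed into one side so that $\Sigma$ becomes a Heegaard surface for $X$.

A bridge surface is \emph{c-weakly reducible} if it has disjoint c-disks on opposite sides. A separating surface in $X$, such as $\Sigma_K$ or a Heegaard surface for $X$, is \emph{strongly irreducible} if it has compressing disks on both sides, and each compressing or $\pd$-compressing disk on one side meets each such disk on the other.

The stabilization of a bridge surface is unique. So is its perturbation: perturbing at either end of a bridge amounts to pushing the middle of that bridge across $\Sigma$ along a bridge disk, and $K$ is connected. The two operations commute. Thus a $(g_0,b_0)$-surface $\Sigma$ determines a $(g,b)$-surface $\Sigma(g,b)$ whenever $g \geq g_0$ and $b \geq b_0$.

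\begin{theorem}\label{stable}
Two bridge surfaces for $K$ with the same genus have a common perturbation. Two with the same number of bridges have a common stabilization, as do two Heegaard surfaces for $X$.
\end{theorem}

The first statement combines Waldhausen's theorem \cite{wald} with a theorem of Hayashi \cite{hayashi}; see the proof of \cite[Theorem 2.2]{z1}. The second is the Reidemeister--Singer theorem, applied in the case of bridge surfaces to $X$ with $2b$ meridional sutures \cite[Section 2]{jtz}.

\begin{lemma}\label{tubing}
Let $0 \leq g \leq \infty$. If $K$ has finitely many irreducible bridge surfaces of genus at most $g$, then it has finitely many of genus at most $g$ which are neither stabilized nor perturbed.
\end{lemma}

\begin{proof}
Let $\Sigma$ be obtained from $\Sigma_1$ by tubing along a bridge $\alpha$. If $\Sigma_1$ is stabilized, so is $\Sigma$. Suppose $\Sigma_1$ is a perturbation. If $\alpha$ misses the two new bridges, their canceling pair survives in $\Sigma$. Otherwise $\alpha$ is one of them or is adjacent to one, and it has a bridge disk $\Delta$ belonging to a canceling pair $(\Delta,\Delta')$. After tubing, $\Delta$ becomes a compressing disk meeting the frontier of a neighborhood of $\Delta'$ once, so $\Sigma$ is stabilized.

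By induction on genus, a surface which is neither stabilized nor perturbed comes from an irreducible surface by tubing alone. Each tubing lowers $b$ and can be done in finitely many ways.
\end{proof}

\section{Normal surfaces in hyperbolic knot exteriors}\label{normal}

From now until Section \ref{conclusion}, $K$ is hyperbolic. We allow triangulations with self-identifications.

\begin{theorem}\cite{ghrs,jr2,bjr}\label{triang}
The exterior $X$ has a one-vertex triangulation $\TT$ such that:
\begin{enumerate}
\item the frontier of a thin collar of $\pd X$ is a normal torus $T$;
\item there is no normal sphere, and $T$ is the only normal torus;
\item each normal annulus with essential boundary is the frontier of a thin neighborhood of an edge in $\pd X$.
\end{enumerate}
\end{theorem}

Indeed, $X$ has a 1-efficient ideal triangulation \cite{ghrs}, and this has an inflation $\TT$ \cite{jr2}. By \cite{bjr}, the two triangulations have the same closed normal surfaces, and $\TT$ is annular-efficient, which gives (3).

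Fix $\TT$ and a slope $r$. A quantity is \emph{bounded} if it has a bound depending only on $\TT$ and $r$. The letter $C$ and the notation $O(\cdot)$ refer to such bounds. An \emph{$r$-surface} is a properly embedded surface whose boundary is empty or consists of curves of slope $r$. Since $\pd X$ has one vertex, there is a unique normal curve $m$ of slope $r$ \cite{js}. There is at most one normal annulus $A$ of slope $r$, and $m$ misses the edge which it links. If there is no such annulus, all references to $A$ should be ignored.

A surface is \emph{octagonal} if it is normal except for one octagon. The \emph{vector} of a normal or octagonal surface counts its triangles and quadrilaterals of each type, and inequalities between vectors are taken coordinatewise. A normal or octagonal $r$-surface $S$ is \emph{unspun} if neither $S \geq T$ nor $S \geq 3A$ holds. Let $M$ be an integer matrix whose kernel consists of the solutions of the matching equations with boundary a multiple of $m$. We extend $\chi$ to a linear function of vectors in the usual way.

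The \emph{length} of a 1-manifold in $S$ is its number of components plus its number of intersections with the 2-skeleton. The \emph{area} of a compact subsurface $F \subset S$ is the number of normal disks it meets, and $\ell(F)$ is the length of its frontier in $S$.

\begin{lemma}\label{iso}
There are constants $\kappa, C>0$ such that every subsurface $F$ of an unspun surface $S$ satisfies
\[ \area(F) \leq -\kappa\,\chi(F) + C(\ell(F)+1). \]
\end{lemma}

\begin{proof}
Some disk type of $T$ and some disk type of $A$ occur boundedly often in $S$. Let $\mathcal S$ be the set of all other triangle and quadrilateral types occurring in $S$. If $u \neq 0$ is a nonnegative integer vector supported on $\mathcal S$ with $Mu=0$, then $2u$ is a two-sided normal $r$-surface with no component $T$ or $A$. As $\pd X$ is incompressible, Theorem \ref{triang} gives $\chi(u)<0$. The conditions are rational, so the same holds for real $u$. By compactness of the unit simplex, there are constants with
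\[ |u| \leq -\kappa\,\chi(u) + C|Mu| \]
for all nonnegative $u$ supported on $\mathcal S$. There are finitely many sets $\mathcal S$, and we may choose the constants to work for all of them.

Now let $u$ count the disks with types in $\mathcal S$ that lie entirely in $F$. Only $O(\ell(F)+1)$ other disks meet $F$. Hence $\area(F)-|u|$, $|\chi(F)-\chi(u)|$, and $|Mu|$ are all $O(\ell(F)+1)$, and the lemma follows.
\end{proof}

The next lemma uses the polynomial growth of normal surfaces, a discrete form of an observation of Plante \cite{plante}.

\begin{lemma}\label{handle}
For every $n$ there is a number $R(n)$ with the following property. Let $G$ be an unspun normal surface, and let $P \subset G$ be a connected subsurface with $\ell(P) \leq n$ and $\area(P)>R(n)$. Then each point of $P$ lies in a connected subsurface $F \subset P$, with area and frontier length at most $R(n)$, which has genus at least three or contains four components of $\pd G$.
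\end{lemma}

\begin{proof}
In this proof, constants may depend on $n$. Let $y$ be the vector of $G$, and number the disks of each type consecutively. On crossing a face, a disk numbered $i$ is followed by one numbered $\pm i + a_0 + \sum a_jy_j$, where the $a_j$ are bounded integers. After $k$ crossings the same holds with $|a_j| \leq Ck$. So the number of disks within $k$ steps of a given disk is at most a fixed polynomial in $k$.

Cut $P$ along the 2-skeleton into cells, at most $n+1$ in each normal disk. Let $N_k$ be the number of cells within $k$ steps of the given point, and let $F_k$ be a regular neighborhood in $P$ of their union. If $F_k \neq P$, then $N_{k+1}>N_k$ and $\ell(F_k) \leq C(N_{k+1}-N_k)$. If, in addition, $F_k$ has genus at most two and contains at most three components of $\pd G$, then $-\chi(F_k) \leq 5+\ell(F_k)$, and Lemma \ref{iso} gives $N_k \leq C(N_{k+1}-N_k)$. This is exponential growth, so it can persist for only boundedly many steps. When it stops, either $F_k$ is the required subsurface or $F_k = P$. The latter is impossible if $R(n)$ is large.
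\end{proof}

A normal or octagonal surface cuts the tetrahedra into \emph{pieces}. The following argument combines the parallelity bundle (see \cite{lackenby}) with the monogons of Floyd and Oertel \cite{fo}.

\begin{lemma}\label{short}
If a connected, two-sided, unspun normal surface $G$ is compressible, then it has a compressing disk whose boundary has bounded length.
\end{lemma}

\begin{proof}
The surface $G$ lies in no ball, since normalizing the boundary of the ball with $G$ as a barrier would produce a normal sphere \cite[Section 3]{jr1}. So cutting $X$ along $G$ gives an irreducible manifold $Y$. Let $G' \subset \pd Y$ be the two copies of $G$.

All but at most six pieces in each tetrahedron are products between parallel normal disks. Let $Y_0$ be a regular neighborhood in $Y$ of the remaining pieces and of the components of $\pd X \cap Y$ which meet them. The rest of $Y$ is an $I$-bundle with horizontal boundary in $G'$. Its frontier consists of vertical annuli whose boundaries have bounded total length $n$. Call a component of this bundle \emph{large} if its horizontal boundary components have area greater than $R(n)$. Let $Y_1$ be the union of $Y_0$ and the components which are not large. Then $Y_1$ meets boundedly many pieces. By Lemma \ref{handle}, no horizontal boundary component of a large component lies in a disk of $G'$.

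We claim that some compressing disk lies in a bounded number of pieces. We may assume that none lies in $Y_1$. Suppose a frontier annulus of $Y_1$ is compressible in $Y_1$. Its boundary curves bound disks in $Y_1$, hence in $G'$. These disks contain no horizontal boundary of a large component, so they are components of $G' \cap Y_1$. Together with the annulus they form a sphere in $\pd Y_1$, so this component of $Y_1$ is a ball. Remove all such balls from $Y_1$, and extend the $I$-bundle across them. The remaining frontier annuli are now incompressible on both sides.

Choose a compressing disk $D$ meeting these annuli minimally. By innermost disk and outermost arc arguments, the intersection consists of spanning arcs. It is nonempty, because $D$ lies neither in $Y_1$ nor in the bundle. An outermost arc cuts off a disk $\Delta \subset D$ whose boundary is a fiber of an annulus $\Lambda$ together with an arc of $G'$. A fiber of an $I$-bundle is not homotopic into the horizontal boundary relative to its endpoints, so $\Delta \subset Y_1$.

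Apply Lemma \ref{handle} at a point of $\pd \Lambda$ in the adjacent large component, and project the resulting subsurface to the base of the bundle. The projection is at most two-to-one. Its image therefore contains either a punctured torus or two boundary circles lying under $\pd G'$. Within a bounded part of the base, we can then find an arc $\alpha$ with both ends under $\Lambda$, and a two-sided curve or an arc $\alpha^*$ with ends under $\pd G'$, such that $\alpha^*$ crosses $\alpha$ once. Cap off the vertical rectangle over $\alpha$ with two parallel copies of $\Delta$. The result is a disk whose boundary crosses a lift of $\alpha^*$ to $G'$ exactly once. It is a compressing disk, and the claim follows.

Thus a compressing disk lies in a regular neighborhood $Y_2$ of boundedly many pieces. There are finitely many possibilities for $Y_2$, with its cell structure and the record of which frontier curves of $G' \cap Y_2$ bound disks on the side away from $Y_2$. These data determine which curves in $G' \cap Y_2$ are essential in $G'$. Choosing one compressing disk for each possibility gives the bound.
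\end{proof}

\section{Strongly irreducible bridge surfaces for hyperbolic knots}\label{strong}

In this section all surfaces lie in $X$, and we write $\Sigma$ in place of $\Sigma_K$. Call an $r$-surface \emph{tight} if it is a strongly irreducible bridge surface, a strongly irreducible Heegaard surface for $X$, or an essential surface with at most two components which separates $X$ into two sides. The last case will be needed in Section \ref{cancel}.

We begin with a variant of Scharlemann's no nesting lemma \cite{sch}.

\begin{lemma}\label{side}
Let $\Sigma$ be tight, and let $\DD$ be a finite union of disjoint disks in the interior of $X$, transverse to $\Sigma$, with $\pd \DD \cap \Sigma = \emptyset$. The sides of $\Sigma$ can be labeled $V$ and $W$ so that each component $P$ of $\DD \cap W$ missing $\pd \DD$ has the following properties:
\begin{enumerate}
\item Each curve of $\pd P$ is homologous mod $2$ in $\Sigma$ to a sum, possibly empty, of other curves of $\pd P$.
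\item If $P$ is an annulus, then one of its boundary curves bounds a disk in $\Sigma$, or the two cobound an annulus in $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Sigma$ is essential, every curve of $\DD \cap \Sigma$ bounds a disk in $\Sigma$, and we are done. Otherwise both sides of $\Sigma$ are compression bodies in the sense of Casson and Gordon \cite{cg}, who allow $\Sigma$ to have boundary. Let $\Gamma$ be a nonempty set of disjoint essential curves bounding disks in one side $V$, and let $\Sigma_\Gamma$ be the result of compressing along them. Then $\Sigma_\Gamma$ is incompressible in the union of $W$ and the 2-handles along $\Gamma$. For if not, the version of Haken's lemma in \cite[Lemma 1.1]{cg} gives disjoint compressing disks in $V$ and $W$. By the loop theorem:
\begin{itemize}
\item[($*$)] if a curve $\alpha \subset \Sigma \setminus \Gamma$ is null-homotopic in the union of $W$ and these 2-handles, then $\alpha$ bounds a disk in $\Sigma_\Gamma$.
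\end{itemize}

We show, working outward in $\DD$, that every curve $\alpha$ of $\DD \cap \Sigma$ bounds a disk on some side of $\Sigma$. Let $P$ be the region just inside $\alpha$, and let $\Gamma$ be the set of other curves of $\pd P$ which are essential in $\Sigma$. By induction and strong irreducibility, these all bound disks on one side, say $V$. If $\Gamma$ is empty or $P \subset V$, then $\alpha$ is null-homotopic on the side containing $P$. Otherwise it is null-homotopic in $V$ by ($*$). Dehn's lemma completes the induction.

Label the sides so that all essential curves of $\DD \cap \Sigma$ bound disks in $V$. None of them bounds a disk in $W$. Let $P \subset W$ be as in the statement, let $\alpha \subset \pd P$ be essential, and let $\Gamma$ consist of the other essential curves of $\pd P$. Then $\Gamma$ is nonempty, and $\alpha$ bounds a disk in $\Sigma_\Gamma$. This proves (1). If $\Gamma = \{\alpha'\}$, this disk contains one or both scars of the compression. In the first case $\alpha$ and $\alpha'$ are parallel. In the second, $\alpha$ bounds a punctured torus in which $\alpha'$ is nonseparating, contradicting (1) for $\alpha'$. This proves (2).
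\end{proof}

An essential surface is isotopic to a normal one. For the other tight surfaces, we use the following theorem of Bachman, Derby-Talbot, and Sedgwick, which extends work of Rubinstein and Stocking.

\begin{theorem}\cite{bds}
A connected strongly irreducible surface in $X$ which lies in no ball is isotopic to an almost normal surface.
\end{theorem}

Their surface has normal boundary. It is either octagonal or obtained from a normal surface by adding one unknotted tube, which we take to follow a segment of an edge. Put each tight surface $\Sigma$ in normal or almost normal position. Let $\Sigma_0$ be the result of compressing the tube if there is one, and let $\Sigma_0=\Sigma$ otherwise. Note that $\Sigma_0$ has at most two components. Write
\[ \Sigma_0 = S + kT \]
with $k$ as large as possible. We call $S$ the \emph{model} of $\Sigma$.

\begin{lemma}\label{model}
The model $S$ is unspun. After isotopy, $\Sigma$ agrees with $S$ outside a regular neighborhood $Z$ of boundedly many of the pieces cut out by $S$. Each $S$ is the model of only finitely many isotopy classes of tight surfaces.
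\end{lemma}

\begin{proof}
If $\Sigma_0 \geq 3A$, then $\Sigma_0-3A$ misses the edge linked by $A$, and three copies of $A$ are components of $\Sigma_0$. This is impossible, so $S$ is unspun.

Choose a thin collar $N = \pd X \times [0,k+1]$ meeting $S$ in $\pd S \times [0,k+1]$, where $\pd X = \pd X \times \{0\}$. Realize the copies of $T$ as the levels $1,\dots,k$. Forming the Haken sum changes nothing outside $N$. Write $N$ as the product of an annulus and a circle of slope $r$. Then $\Sigma_0 \cap N = \tau \times S^1$, where $\tau$ is a 1-manifold with $|\pd S|$ endpoints on each boundary circle of the annulus.

Closed curves of $\tau$, and arcs with both ends at level $0$, give components of $\Sigma_0$. So there are at most two of these, and hence at most two arcs with both ends at level $k+1$. The tube is attached to at most two components of $\Sigma_0 \cap N$. Thus all but at most six curves of $\pd S \times \{k+1\}$ lie on components of $\Sigma \cap N$ which are spanning annuli. By an isotopy of $N$ fixing level $k+1$, make these annuli vertical, so that they lie in $S$.

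The vertical annuli cut $N$ into regions. No component of $\Sigma$ lies in $N$, since each carries a nonabelian subgroup of $\pi_1(X)$. So the rest of $\Sigma \cap N$ lies in regions containing one of the six curves or the place where the tube leaves $N$. These regions meet boundedly many pieces, because $m$ has bounded length. The part of the tube outside $N$ lies in one piece. This gives $Z$.

Finally, fix $S$ and return to the position before this isotopy. The tube meets $N$ within a block of height at most two, bounded by half-integer levels or by ends of $N$. There are finitely many possibilities for $\Sigma$ in this block and outside $N$. In each of the at most two remaining blocks, $\Sigma$ is the product of $S^1$ with a 1-manifold having given endpoints and at most two closed components. There are finitely many such surfaces up to isotopy relative to the boundary and Dehn twists along a $\pd$-parallel torus. These twists are isotopic to the identity of $X$.
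\end{proof}

In the next two lemmas, $\Sigma$ is tight with model $S$, and $G$ is a two-sided unspun normal surface. We assume that their vectors $x$ and $y$ satisfy
\begin{equation}\label{approx}
|x_i-\lambda y_i| \leq \eps\lambda \quad \text{for all } i, \qquad \text{where } \lambda \geq 1/\eps.
\end{equation}
Here $\eps>0$ is smaller than a constant depending only on $\TT$ and $r$. None of the bounds below depends on $\eps$, $\lambda$, or $G$.

\begin{lemma}\label{stack}
After normal isotopy, $G$ has a product neighborhood $G \times J$ disjoint from $Z$, where $J=[-h,h]$ and $h \geq \lambda/C$, and there is a map $f: G \to \mathbb R/\mathbb Z$ such that
\[ \Sigma \cap (G \times J) = \{(p,s) : s \equiv f(p) \bmod 1\}. \]
The fibers lie in simplices of $\TT$, a lift of $f$ varies by $O(\eps\lambda)$ on each normal disk, and $f$ has degree zero on each component of $\pd G$.
\end{lemma}

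\begin{proof}
Coorient $G$ and orient the edges. Define the \emph{height} of the $j$th point of $S$ on an edge, over the $i$th point of $G$ on that edge, to be
\begin{equation}\label{height}
\pm\left( (j-\tfrac12) - \lambda(i-\tfrac12) \right),
\end{equation}
where the sign compares the two orientations.

Number the parallel disks of each type consecutively. The position of a corner of a disk along its edge is found from the number of the disk by adding or subtracting normal coordinates. The rule is the same for $S$ and $G$, apart from a bounded contribution of the octagon. Let $\sigma$ be the $i$th disk of some type in $G$, and let $\tilde\sigma$ be the $j$th disk of that type in $S$. By \eqref{approx}, the height of each corner of $\tilde\sigma$ over the corresponding corner of $\sigma$ is given by \eqref{height}, with one sign for all corners, up to an error $O(\eps\lambda)$ which does not depend on $j$.

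It follows that every point of $S$ with height in $[-\lambda/3,\lambda/3]$ over a corner of $\sigma$ is a corner of a disk parallel to $\sigma$. These disks differ by integer translations in height, and the families for distinct disks $\sigma$ are disjoint. Over adjacent disks of $G$ they are joined along their common normal arcs. Interpolate the heights over the arcs and then over the disks of $G$, and reduce mod $1$ to obtain $f$. By a normal isotopy, we may realize all these disks as graphs of the interpolated heights in a product neighborhood of $G$. The other disks of $S$ then miss $G \times [-\lambda/4,\lambda/4]$.

One circuit of a component of $\pd G$ lifts to a path in $\pd S$ consisting of as many normal arcs as $m$. This path closes up, so $f$ has degree zero there. Finally, each piece defining $Z$ meets $G \times [-\lambda/4,\lambda/4]$ within an interval of heights of length $O(\eps\lambda)$. For small $\eps$, some interval of length at least $\lambda/C$ avoids them all. Move $G$ to its middle level.
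\end{proof}

\begin{lemma}\label{incomp}
Every component of $G$ is incompressible.
\end{lemma}

\begin{proof}
Restrict the product neighborhood to one component, which we again call $G$. It is neither $T$ nor $A$, as we now check in the only case requiring it: we shall apply the lemma to surfaces $G$ which omit a disk type of each, and we add this to our assumptions. Thus $\chi(G)<0$.

Suppose $G$ is compressible. By Lemma \ref{short}, there is a compressing disk whose boundary $c$ has bounded length. We may assume that it is the union of $c \times [0,h]$ and a disk $D^+$ whose interior misses $G \times J$. Let $d$ be the degree of $f$ on $c$, so $d=O(\eps\lambda)$. We take $\eps$ so small that each quantity below of size $O(\eps\lambda)$ is less than $h/4$.

\medskip
\noindent\emph{Case 1: $d=0$.} Let $\tilde f$ be a lift of $f$ on $c$ taking a value in $[0,1)$, and let $c_j \subset \Sigma$ be the graph of $\tilde f+j$. Apply Lemma \ref{side} to the disk
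\[ D^+ \cup \{(p,s) \in c \times J : s \geq \tilde f(p)-\tfrac12\}. \]
One of the two annuli between $c_0$, $c_1$, and $c_2$ lies in $W$. So $\Sigma$ contains a surface $E$ which is a disk bounded by some $c_j$ or an annulus bounded by some $c_j \cup c_{j+1}$, with these indices among $0,1,2$.

The surface $E \setminus Z$ is a planar subsurface of $S$ which misses $\pd S$ and has bounded frontier length. Its Euler characteristic is thus bounded below, and its area is bounded by Lemma \ref{iso}. Therefore its component containing $c_j$ stays in $G \times J$, at heights $O(\eps\lambda)$. This component does not reach $Z$, so it is all of $E$.

If $E$ is a disk, projection to $G$ shows that $c$ is null-homotopic in $G$, a contradiction. Suppose $E$ is an annulus. The side of $\Sigma$ lying directly above a point of $\Sigma \cap (G \times J)$ is a locally constant function of that point. It is different at $c_j$ and $c_{j+1}$, since these lie on consecutive sheets. This is again a contradiction.

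\medskip
\noindent\emph{Case 2: $d \neq 0$.} Orient $c$ so that $d>0$. Since $f$ has degree zero on $\pd G$, the curve $c$ is nonseparating. There is a connected subsurface of $G \setminus \eta(c)$, adjacent to $c$ and of bounded area and frontier length, which contains a component of $\pd G$ or a punctured torus. This follows from Lemma \ref{handle} if $G \setminus \eta(c)$ has large area, and from $\chi(G)<0$ otherwise.

We may therefore choose a simple closed curve $\gamma$ disjoint from $c$ on which $f$ has degree zero, an arc $\beta$ from a point $p_0 \in c$ to $\gamma$ with interior missing $c \cup \gamma$, and a path $\xi$ which begins by following $\beta$. All have bounded length, and they have one of the following forms:
\begin{enumerate}
\item[(i)] $\gamma$ is $\pd$-parallel, and $\xi$ crosses $\gamma$ once and ends on $\pd G$.
\item[(ii)] $\gamma$ is nonseparating in a punctured torus on which $f$ is null-homotopic, and $\xi$ is a loop crossing $\gamma$ once.
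\item[(iii)] $\gamma$ bounds a punctured torus on which $f$ is not null-homotopic, and $\xi$ is a loop which enters it, follows a loop of degree $d' \neq 0$, and leaves again.
\end{enumerate}

Parametrize $c$ by $u \in [0,1]$, starting at $p_0$. Lift $f$ to $\tilde f$ along this path and along $\beta \cup \gamma$, starting from a common value $\tilde f(p_0) \in [0,1)$. At $u=1$ the lift has increased by $d$. For $t \in \mathbb Z+\frac12$ with $t=O(\eps\lambda)$, define
\begin{align*}
\Delta_t &= D^+ \cup \{(c(u),s) : \tilde f(c(u))+t \leq s \leq h\} \\
&\qquad \cup \{(p,s) : p \in \beta,\ t \leq s-\tilde f(p) \leq t+d\},\\
\Lambda_t &= \{(p,s) : p \in \gamma,\ t \leq s-\tilde f(p) \leq t+d\}.
\end{align*}
The first two parts of $\Delta_t$ form a disk, bounded by one turn of a helix and a vertical segment of length $d$ over $p_0$. The third part is a band attached along this segment. So $\Delta_t$ is an embedded disk. It meets the annulus $\Lambda_t$ in a spanning arc, and the rest of its boundary misses $\Sigma$. Cut $\Lambda_t$ along this arc and attach two parallel copies of $\Delta_t$. This gives an embedded disk $D_t$, which we may take transverse to $\Sigma$. Its boundary misses $\Sigma$, and the side containing it changes when $t$ increases by one.

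Let $\gamma_j \subset \Sigma$ be the graph of $\tilde f+j$ over $\gamma$. The surface $\Sigma$ meets $\Lambda_t$ in the circles $\gamma_j$ with $t<j<t+d$. It meets $\Delta_t$ in closed curves and in $d/2$ arcs which pair off these circles. A point of $\Sigma \cap \Delta_t$ at height below $h/2$ can be followed down a helix and along $\beta$ to $\Lambda_t$. So the closed curves miss $G \times [-h/2,h/2]$. Hence $\Sigma \cap D_t$ consists of curves missing $G \times [-h/2,h/2]$, together with one band sum for each arc. The band sum of $\gamma_j$ and $\gamma_{j'}$ is homologous mod $2$ to $\gamma_j+\gamma_{j'}$.

Construct a second such disk using a parallel copy of the compressing disk, on the side of $c$ away from $\beta$, and extending $\beta$ and $\xi$ to its boundary. Use a parameter $t'$ such that $t-t'$ is odd and exceeds $d$ plus the variation of $\tilde f$. The band and annulus of the second disk then pass underneath $D_t$, so the two disks are disjoint. Their boundaries lie on opposite sides of $\Sigma$. Apply Lemma \ref{side} to their union. One of them has boundary in $V$, and as the rest of the argument applies equally to either, we suppose it is $D_t$.

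Any one of the band sums in $D_t$ borders a component of $D_t \cap W$, and this component misses $\pd D_t$. By Lemma \ref{side}(1), there is a nonempty set $I$ of integers in $(t,t+d)$ such that $\gamma_I=\sum_{j \in I}\gamma_j$ is homologous mod $2$ to curves missing $G \times [-h/2,h/2]$. Thus every closed curve or proper arc of $\Sigma$ in this region crosses $\gamma_I$ an even number of times.

Let $\xi_j$ be the lift of $\xi$ to $\Sigma$ starting at height $\tilde f(p_0)+j$, and let $\varphi(j)$ be its mod $2$ intersection number with $\gamma_I$. In cases (i) and (ii), $\xi_j$ crosses only $\gamma_j$. In case (iii), it crosses $\gamma_j$ and $\gamma_{j+d'}$. In all cases $\varphi$ is not identically zero, and it vanishes for $|j|$ beyond $O(\eps\lambda)$. Let $j$ be largest with $\varphi(j)=1$. Join the initial points of $\xi_j$ and $\xi_{j+d}$ by one turn of a helix over $c$. In cases (ii) and (iii), join their terminal points in the same way. The helices miss $\gamma_I$. We obtain a closed curve or proper arc at heights $O(\eps\lambda)$ whose intersection number with $\gamma_I$ is $\varphi(j)+\varphi(j+d)=1$. This contradiction completes the proof.
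\end{proof}

We can now describe all but finitely many tight surfaces.

\begin{theorem}\label{sum}
Let $K$ be a hyperbolic knot and $r$ a slope. There are a finite set $\mathcal G$ of connected essential normal $r$-surfaces and a constant $\delta>0$ such that, with finitely many exceptions up to isotopy, every tight $r$-surface $\Sigma$ satisfies
\[ \Sigma_0 = H+nG, \qquad G \in \mathcal G, \qquad n \geq \max\{3,\delta|\chi(\Sigma)|\}, \]
where $H$ is normal or octagonal. Moreover, for each $g<\infty$ and all but finitely many $\Sigma$ of genus at most $g$, we may take $G$ to have genus at most one.
\end{theorem}

\begin{proof}
Fix a sufficiently small $\eps$ and an integer $Q>2/\eps$, and let $q$ be the number of normal disk types. Let $x$ be the vector of the model of $\Sigma$, and put $w=\max x_i$. By Lemma \ref{model}, we may assume that $w$ is as large as we wish.

Dirichlet's theorem gives an integer $1 \leq \nu \leq Q^q$ and an integer vector $z$ with $|\nu x_i/w-z_i| \leq 1/Q$ for all $i$. Put $y=2z$ and $\lambda=w/(2\nu)$. Then \eqref{approx} holds for large $w$. The vector $y$ is nonnegative and nonzero, and its entries are at most $2Q^q$. Also $y_i=0$ whenever $x_i<\lambda/2$. Hence $y$ has compatible quadrilateral types, and it omits a disk type of $T$ and one of $A$.

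Only the octagon contributes to $Mx$, so $|Mx|$ is bounded. Thus $|My|=O(\eps)$, and $My=0$ because it is an integer vector. Therefore $y$ is the vector of an unspun normal $r$-surface from a finite list. It is two-sided because $y=2z$. Its components have negative Euler characteristic and are incompressible by Lemma \ref{incomp}, so they are essential. Let $G$ be one of them. By \eqref{approx} we have $x \geq (\lambda/2)y$, so we may take $n=\lfloor \lambda/2 \rfloor$. The lower bound on $n$ follows from $\lambda \geq w/(2Q^q)$ and $|\chi(\Sigma)|=O(w)$.

Finally, the Euler characteristic of an $r$-surface with its boundary capped off is a linear function $\hat\chi$ of its vector. If $\Sigma$ has genus at most $g$, then $\hat\chi(x)=O(g+1)$. For small $\eps$ and large $w$, \eqref{approx} gives $|\hat\chi(y)|<1$. So $\hat\chi(y)=0$, and some component has genus at most one.
\end{proof}

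For $1 \leq g \leq \infty$, call a hyperbolic knot \emph{$g$-small} if $X$ contains no essential closed or meridional surface of genus at most $g$. Small hyperbolic knots are $\infty$-small.

\begin{corollary}\label{finite}
If $K$ is $g$-small, then each of the following classes contains finitely many surfaces of genus at most $g$:
\begin{enumerate}
\item strongly irreducible bridge surfaces;
\item strongly irreducible Heegaard surfaces for $X$;
\item separating essential surfaces with two boundary curves and no closed component.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1) and (2), apply Theorem \ref{sum} with $r$ the meridian. The surface $G$ would be closed or meridional, and would have genus at most one if $g<\infty$. For (3), only finitely many slopes occur \cite{hatcher}, and we apply the theorem to each. Since $n \geq 3$ and $\Sigma$ has two boundary curves, $G$ would be closed. In each case there is no such $G$.
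\end{proof}

For Seifert surfaces of small knots, the finiteness in (3) is due to Wilson \cite{wilson}.

\section{Weakly reducible bridge surfaces}\label{weak}

Here we rely on a theorem of Tomova.

\begin{theorem}\cite{tomova}\label{tom}
If $\Sigma$ is an irreducible, c-weakly reducible bridge surface, then either $\Sigma$ is removable or $X$ contains an essential closed or meridional surface.
\end{theorem}

Her essential surface is a component of a surface obtained from $\Sigma$ by compressing along c-disks, so its genus is at most that of $\Sigma$. For $g$-small knots, it remains to count removable surfaces, and these come from Heegaard surfaces for $X$.

\begin{lemma}\label{heeg}
If $K$ is $g$-small, then $X$ has finitely many unstabilized Heegaard surfaces of genus at most $g$.
\end{lemma}

\begin{proof}
Such a surface $\Sigma'$ untelescopes into nontrivial strongly irreducible splittings, glued along closed incompressible surfaces of smaller genus \cite{st2}. These surfaces must be $\pd$-parallel tori. So $\Sigma'$ is the amalgamation of a strongly irreducible splitting of a copy of $X$ with some number of splittings of $T^2 \times I$. None of the latter is stabilized.

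By \cite{st1}, the product $T^2 \times I$ has just one nontrivial unstabilized splitting, which has genus two. Amalgamating two copies gives a genus three splitting of $T^2 \times I$, which is therefore stabilized. Hence at most one copy occurs. Each strongly irreducible splitting thus accounts for at most two surfaces $\Sigma'$, and Corollary \ref{finite} applies.
\end{proof}

\begin{lemma}\label{wr}
If $K$ is $g$-small, then it has finitely many irreducible, c-weakly reducible bridge surfaces of genus at most $g$.
\end{lemma}

\begin{proof}
By Theorem \ref{tom}, such a surface $\Sigma$ is removable. Let $\Sigma'$ be the corresponding Heegaard surface for $X$. If $\Sigma'$ were stabilized, $\Sigma$ would be too \cite[Lemma 4.1]{z2}. As in the proof of that lemma, $\Sigma$ is recovered by pushing $K$ across $\Sigma'$ along a vertical arc of the compression body between $\pd X$ and $\Sigma'$.

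Any two such arcs are isotopic. Indeed, this is clear for arcs which are vertical in the product cut off by one complete disk system, and any two complete disk systems are related by disk slides, each of which can be made in the complement of some vertical arc. So $\Sigma'$ determines $\Sigma$, and the result follows from Lemma \ref{heeg}.
\end{proof}

\section{Essentially cancelable bridge surfaces}\label{cancel}

Following \cite{z2}, call a cancelable surface $\Sigma$ \emph{essentially cancelable} if pushing $K$ onto a curve $c \subset \Sigma$ leaves an essential surface $\Sigma \setminus \eta(c)$ in $X$. Since our definition of strong irreducibility involves all $\pd$-compressing disks, we check that no other class remains.

\begin{lemma}\label{tri}
An irreducible bridge surface $\Sigma$ for a hyperbolic knot is strongly irreducible, c-weakly reducible, or essentially cancelable.
\end{lemma}

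\begin{proof}
Suppose $\Sigma$ is neither strongly irreducible nor c-weakly reducible. As $K$ is nontrivial, $\Sigma_K$ has compressing disks on both sides. So there are disjoint disks on opposite sides, each a compressing or $\pd$-compressing disk.

A $\pd$-compressing disk meets $\Sigma_K$ in an essential arc, which we regard as joining punctures. If the punctures are distinct, the arc is a shadow, and the curve around it bounds a compressing disk. If the arc is a loop at a puncture $p$, it can be pushed off $p$ in two ways. One of the resulting curves bounds a compressing disk, and the other bounds a disk meeting $K$ once. If the latter is not a cut disk, the loop cuts off a disk containing a single puncture $p'$. The arc from $p$ to $p'$ in this disk is then a shadow, and we may replace the loop by it while preserving disjointness. So we may assume that both curves associated to a loop bound c-disks.

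If one of our two disks is a compressing disk, or if the two arcs share no puncture, these curves give disjoint c-disks on opposite sides. The same is true if exactly one arc is a loop, or if both are loops at $p$ with unlinked ends: push one loop off $p$ on the side away from the other arc. If both are loops with linked ends, their compressing curves meet once and $\Sigma$ is stabilized. The only remaining possibility is two shadows with a common puncture. Since $\Sigma$ is not perturbed, they share both punctures, and $\Sigma$ is cancelable.

Let $c$ be the union of the shadows, and put $F=\Sigma \setminus \eta(c)$. A compressing disk for $F$ would be a compressing disk for $\Sigma_K$, disjoint from the compressing disk around the bridge on the other side. So $F$ is incompressible. Since $K$ is neither trivial nor a torus knot, no component of $F$ is a disk or annulus. Hence $F$ is essential.
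\end{proof}

\begin{lemma}\label{ec}
If $K$ is $g$-small, then it has finitely many essentially cancelable bridge surfaces of genus at most $g$.
\end{lemma}

\begin{proof}
The surface $F=\Sigma \setminus \eta(c)$ belongs to class (3) of Corollary \ref{finite}. It determines $\Sigma$: close up $F$ with an annulus containing $K$, divide $K$ into two arcs, and push them to opposite sides.
\end{proof}

\section{Conclusion}\label{conclusion}

Lemma \ref{tri}, Corollary \ref{finite}, and Lemmas \ref{wr} and \ref{ec} show that a $g$-small knot has finitely many irreducible bridge surfaces of genus at most $g$. With Lemma \ref{tubing}, this gives the following.

\begin{corollary}\label{all}
Let $1 \leq g \leq \infty$. A $g$-small hyperbolic knot has only finitely many bridge surfaces of genus at most $g$ which are neither stabilized nor perturbed.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{fixed}]
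Every $(g,b)$-surface has the form $\Sigma(g,b)$ for some $\Sigma$ in the finite set of Corollary \ref{all}. By Theorem \ref{stable}, these all coincide once $b$ is large.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
If $K$ is hyperbolic, (1) is Corollary \ref{all} with $g=\infty$. Otherwise $K$ is trivial or a torus knot. It then has at most two irreducible bridge surfaces \cite{otal,hs,sto,ozawa,z2}, and (1) follows from Lemma \ref{tubing}.

For (2), let $\mathcal I$ be the finite set in (1). Each $(g,b)$-surface is $\Sigma(g,b)$ for some $\Sigma \in \mathcal I$. Given $\Sigma,\Sigma' \in \mathcal I$, let $g_1$ be the larger of their genera and $b_1$ the larger of their numbers of bridges. By Theorem \ref{stable}, $\Sigma(g_1,b_1)$ and $\Sigma'(g_1,b_1)$ have both a common perturbation and a common stabilization. So $\Sigma(g,b)=\Sigma'(g,b)$ whenever both are defined and at least one of $g$ and $b$ is large. There are finitely many pairs $\Sigma,\Sigma'$, so uniqueness fails for only finitely many $(g,b)$. Existence also fails for only finitely many, since $K$ has both a bridge sphere and a surface with $b=1$.

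The finiteness in (3) is Lemma \ref{heeg} for hyperbolic knots. For torus knots it follows from \cite{schultens,brz,moriah}, and for the unknot from \cite{st1}. Uniqueness in large genus then follows from Theorem \ref{stable}.
\end{proof}

We have not estimated the size of the exceptional set in the Main Theorem. We note, however, that in a fixed genus the strongly irreducible surfaces are controlled by essential surfaces of genus at most one, by Theorem \ref{sum}. Essential surfaces of higher genus enter the proof of Theorem \ref{fixed} only through weak reduction, and we expect that they are harmless.

\begin{conjecture}
Let $K$ be a hyperbolic knot whose exterior contains no essential meridional surface of genus at most one. Then for each $g \geq 1$, the knot $K$ has a unique $(g,b)$-bridge surface for all sufficiently large $b$.
\end{conjecture}

Theorem \ref{fixed} proves this for $g=1$, and the Main Theorem proves it in every genus when $K$ is small.

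\begin{thebibliography}{99}

\bibitem{bds} D. Bachman, R. Derby-Talbot, and E. Sedgwick, \emph{Almost normal surfaces with boundary}, Contemp. Math. 597 (2013); arXiv:1203.4632.

\bibitem{brz} M. Boileau, M. Rost, and H. Zieschang, \emph{On Heegaard decompositions of torus knot exteriors and related Seifert fibre spaces}, Math. Ann. 279 (1988).

\bibitem{bjr} B. Bryant, W. Jaco, and J. H. Rubinstein, \emph{Efficient triangulations and boundary slopes}, Topology Appl. 297 (2021); arXiv:2006.14701.

\bibitem{cg} A. Casson and C. McA. Gordon, \emph{Reducing Heegaard splittings}, Topology Appl. 27 (1987).

\bibitem{coga} T. Colding and D. Gabai, \emph{Effective finiteness of irreducible Heegaard splittings of non-Haken 3-manifolds}, Duke Math. J. 167 (2018).

\bibitem{coward} A. Coward, \emph{Algorithmically detecting the bridge number of hyperbolic knots}, arXiv:0710.1262.

\bibitem{cgls} M. Culler, C. McA. Gordon, J. Luecke, and P. Shalen, \emph{Dehn surgery on knots}, Ann. of Math. 125 (1987).

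\bibitem{fo} W. Floyd and U. Oertel, \emph{Incompressible surfaces via branched surfaces}, Topology 23 (1984).

\bibitem{ghrs} S. Garoufalidis, C. Hodgson, J. H. Rubinstein, and H. Segerman, \emph{1-efficient triangulations and the index of a cusped hyperbolic 3-manifold}, Geom. Topol. 19 (2015).

\bibitem{hatcher} A. Hatcher, \emph{On the boundary curves of incompressible surfaces}, Pacific J. Math. 99 (1982).

\bibitem{hayashi} C. Hayashi, \emph{Stable equivalence of Heegaard splittings of 1-submanifolds in 3-manifolds}, Kobe J. Math. 15 (1998).

\bibitem{hs} C. Hayashi and K. Shimokawa, \emph{Heegaard splittings of the trivial knot}, J. Knot Theory Ramifications 7 (1998).

\bibitem{jr1} W. Jaco and J. H. Rubinstein, \emph{0-efficient triangulations of 3-manifolds}, J. Differential Geom. 65 (2003).

\bibitem{jr2} W. Jaco and J. H. Rubinstein, \emph{Inflations of ideal triangulations}, Adv. Math. 267 (2014).

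\bibitem{js} W. Jaco and E. Sedgwick, \emph{Decision problems in the space of Dehn fillings}, Topology 42 (2003).

\bibitem{jkot} Y. Jang, T. Kobayashi, M. Ozawa, and K. Takao, \emph{A knot with destabilized bridge spheres of arbitrarily high bridge number}, J. London Math. Soc. 93 (2016).

\bibitem{jtz} A. Juh\'asz, D. Thurston, and I. Zemke, \emph{Naturality and mapping class groups in Heegaard Floer homology}, Mem. Amer. Math. Soc. 273 (2021).

\bibitem{lackenby} M. Lackenby, \emph{The crossing number of composite knots}, J. Topol. 2 (2009).

\bibitem{li1} T. Li, \emph{Heegaard surfaces and measured laminations, I: The Waldhausen conjecture}, Invent. Math. 167 (2007).

\bibitem{li2} T. Li, \emph{Heegaard surfaces and measured laminations, II: Non-Haken 3-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem{moriah} Y. Moriah, \emph{Heegaard splittings of Seifert fibered spaces}, Invent. Math. 91 (1988).

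\bibitem{mss} Y. Moriah, S. Schleimer, and E. Sedgwick, \emph{Heegaard splittings of the form $H+nK$}, Comm. Anal. Geom. 14 (2006).

\bibitem{oertel} U. Oertel, \emph{Closed incompressible surfaces in complements of star links}, Pacific J. Math. 111 (1984).

\bibitem{otal} J.-P. Otal, \emph{Pr\'esentations en ponts du n\oe ud trivial}, C. R. Acad. Sci. Paris 294 (1982); \emph{Pr\'esentations en ponts des n\oe uds rationnels}, London Math. Soc. Lecture Note Ser. 95 (1985).

\bibitem{ozawa} M. Ozawa, \emph{Nonminimal bridge positions of torus knots are stabilized}, Math. Proc. Cambridge Philos. Soc. 151 (2011).

\bibitem{plante} J. Plante, \emph{Foliations with measure preserving holonomy}, Ann. of Math. 102 (1975).

\bibitem{sch} M. Scharlemann, \emph{Local detection of strongly irreducible Heegaard splittings}, Topology Appl. 90 (1998).

\bibitem{st1} M. Scharlemann and A. Thompson, \emph{Heegaard splittings of (surface)$\,\times I$ are standard}, Math. Ann. 295 (1993).

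\bibitem{st2} M. Scharlemann and A. Thompson, \emph{Thin position for 3-manifolds}, Contemp. Math. 164 (1994).

\bibitem{sto} M. Scharlemann and M. Tomova, \emph{Uniqueness of bridge surfaces for 2-bridge knots}, Math. Proc. Cambridge Philos. Soc. 144 (2008).

\bibitem{schultens} J. Schultens, \emph{Heegaard splittings of Seifert fibered spaces with boundary}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem{tomova} M. Tomova, \emph{Thin position for knots in a 3-manifold}, J. London Math. Soc. 80 (2009).

\bibitem{wald} F. Waldhausen, \emph{Heegaard-Zerlegungen der 3-Sph\"are}, Topology 7 (1968).

\bibitem{wilson} R. Wilson, \emph{Knots with infinitely many incompressible Seifert surfaces}, J. Knot Theory Ramifications 17 (2008).

\bibitem{z1} A. Zupan, \emph{Bridge and pants complexities of knots}, J. London Math. Soc. 87 (2013).

\bibitem{z2} A. Zupan, \emph{Uniqueness of higher genus bridge surfaces for torus knots}, Math. Proc. Cambridge Philos. Soc. 159 (2015).

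\end{thebibliography}

\end{document}
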